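\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\dbar}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\MA}{MA}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[]{Harmonic maps into the space of K\"ahler metrics and their quantization.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem for harmonic maps from any compact Riemannian manifold with boundary to the space of K\"ahler potentials on any compact K\"ahler manifold. The solution has bounded Laplacian, as in Chen's theorem on geodesics. When the K\"ahler class comes from a line bundle $L$, the solution is the limit of harmonic maps to the spaces of hermitian norms on $H^0(X,kL)$. The spectral measures of the derivatives converge too, and so do the energies. These questions were studied for toric manifolds by Rubinstein and Zelditch. We also identify the solution with the energy minimizer of Korevaar and Schoen, and solve the Dirichlet problem for the Wess--Zumino--Witten equation.
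\end{abstract}

\maketitle

\section{Introduction}

Throughout this paper $(X,\omega)$ is a compact connected K\"ahler manifold of dimension $n$, and
$$
\HH=\{\psi\in C^\infty(X);\ \omega_\psi:=\omega+i\ddbar\psi>0\}.
$$
We write $\MA(\psi)$ for the probability measure proportional to $\omega_\psi^n$. The norms of $L^2(\MA(\psi))$ make $\HH$ a Riemannian manifold of nonpositive curvature, see \cite{Do2}. Much is known about its geodesics. Chen \cite{Ch} joined any two points by a weak geodesic with bounded Laplacian. In the polarized case Phong and Sturm \cite{PS} approximated it by geodesics in finite dimensional symmetric spaces, and Chen and Sun \cite{CS} proved that the lengths converge. Berndtsson \cite{Be2} showed that the whole spectral distribution of the tangent vectors converges.

A geodesic is a harmonic map from an interval. Here we replace the interval by a compact connected Riemannian manifold $M$ of dimension $m$, with smooth nonempty boundary. A map $u:M\to\HH$ is a function on $M\times X$, and its energy is
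\begin{equation}\label{energy}
E(u)=\int_M\int_X\sum_a u_a^2\,\MA(u)\,dy .
\end{equation}
The subscript $a$ denotes differentiation along a local orthonormal frame $e_1,\dots,e_m$ of $M$. The Euler--Lagrange equation is
\begin{equation}\label{harm}
c(u):=\Delta u-\sum_a|\dbar u_a|^2_{\omega_u}=0,
\end{equation}
where $\Delta$ is the Laplacian of $M$, while $\partial$ and $\dbar$ act on $X$.

There are two basic questions about this equation. Can it be solved with given boundary values? Is the solution a limit of harmonic maps to the finite dimensional spaces? Rubinstein and Zelditch \cite{RZ} answered both for torus invariant data on toric manifolds, where the Legendre transform makes \eqref{harm} linear, and Feng \cite{Fe} treated invariant data on abelian varieties. Without symmetry, the closest work is that of Wu \cite{Wu1}, \cite{Wu2}. For domains in Euclidean space he constructs a continuous Perron envelope, which solves the equation if it is of class $C^2$, and approximates it uniformly by finite dimensional solutions. The theory of Korevaar and Schoen \cite{KS} provides another candidate. It takes values in the metric completion of $\HH$, whose elements need not be bounded functions. The equation also occurs in the recent work of Li and Sheng \cite{LS} on fiber bundles. To our knowledge there has been no second order estimate for either candidate when $m>1$, no proof that they agree, and no convergence result for derivatives or energies outside the symmetric cases.

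Let $\mathcal C$ be the class of functions that lie in $W^{2,p}(M\times X)$ for all finite $p$ and have bounded Laplacian for the product metric. They are of class $C^{1,\alpha}$ up to the boundary for all $\alpha<1$. We call $u\in\mathcal C$ a \emph{subsolution} if, almost everywhere,
\begin{equation}\label{sub}
\Delta u+2\re\sum_a Y_a(u_a)+\sum_a|Y_a|^2_{\omega_u}\geq0
\quad\text{for all } Y_1,\dots,Y_m\in T^{1,0}X.
\end{equation}
A \emph{weak harmonic map} is a subsolution such that, almost everywhere,
\begin{equation}\label{weak}
\mathcal W(u):=\Delta u\,\omega_u^n-n\sum_a i\partial u_a\wedge\dbar u_a\wedge\omega_u^{n-1}=0 .
\end{equation}
Where $\omega_u>0$ the two conditions amount to \eqref{harm}. For $m=1$ they define Chen's geodesics.

\begin{thm}\label{exist}
Every smooth map $f:\partial M\to\HH$ is the boundary value of a unique weak harmonic map $u$. It satisfies
$$
0\leq\omega_u\leq C\omega,\qquad 0\leq\Delta u\leq C,\qquad \sum_a|\dbar u_a|^2_\omega\leq C .
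$$
\end{thm}

Nothing is assumed about the curvature of $M$ or the convexity of its boundary. In no dimension $m$ can one expect $u$ to be of class $C^2$. Indeed, a geodesic is also a weak harmonic map from the product of an interval and a closed manifold, and geodesics need not be $C^2$, \cite{DL}.

Suppose next that $\omega$ is the curvature of a hermitian line bundle $L$, so that $\omega=i\ddbar\phi_0$ for the local weights $\phi_0$. Let $V_k=H^0(X,kL)$, let $d_k$ be its dimension, and let $\HH_k$ be the space of hermitian norms on $V_k$. If $K\in\HH_k$ has the orthonormal basis $s_j$, its Bergman function is $B_K=\sum|s_j|^2$. We pass between $\HH$ and $\HH_k$ by
$$
\|s\|^2_{Hilb_k(\psi)}=\int_X|s|^2e^{-k\psi}\MA(\psi),\qquad FS_k(K)=\frac1k\log\frac{B_K}{d_k}.
$$
A tangent vector to $\HH_k$ is a selfadjoint endomorphism $A=K^{-1}\dot K$, and we give it the squared length $\tr A^2/(k^2d_k)$. The resulting distance and energy are denoted $\dist_k$ and $E_k$. By Hamilton's theorem \cite{Ha} there is a unique harmonic map
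$$
H_k:M\to\HH_k,\qquad H_k=Hilb_k(f)\ \text{ on }\partial M.
$$
It is smooth up to the boundary and minimizes $E_k$.

For $v\in T_yM$ put $A_k(v)=H_k^{-1}\partial_vH_k$. We associate two probability measures on $\R$ to $v$. The first, $\nu_{k,v}$, gives mass $1/d_k$ to each eigenvalue of $k^{-1}A_k(v)$. The second is the direct image
$$
\mu_v=(-\partial_vu)_*\MA(u(y,\cdot)).
$$
At a boundary point $y$ we let $T_{k,\xi}$ be the Toeplitz operator with symbol $\xi$. This is multiplication by $\xi$ followed by orthogonal projection to $V_k$, for the scalar product defining $Hilb_k(f(y))$.

\begin{thm}\label{main}
Let $u$ be the map in Theorem \ref{exist}. There is a constant $C$ such that the following holds as $k$ tends to infinity.

(a) On all of $M\times X$,
$$
-\frac{n\log k+C}{k}\leq FS_k(H_k)-u\leq\frac{C}{k^2}.
$$

(b) If $y\in\partial M$ and $v\in T_yM$ is a unit vector, then in operator norm
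$$
\|k^{-1}A_k(v)+T_{k,\partial_vu}\|\leq C\sqrt{\frac{\log k}{k}}.
$$

(c) For all $y\in\partial M$, and for almost all $y\in M$, the measures $\nu_{k,v}$ tend weakly to $\mu_v$ for every $v\in T_yM$.

(d) $E_k(H_k)$ tends to $E(u)$, and the energy densities converge in $L^1(M)$.
\end{thm}

The uniform convergence in (a) is due to Berndtsson for geodesics and to Wu for Euclidean domains, and our proof of that part follows theirs. Part (b) says that the finite dimensional Dirichlet-to-Neumann maps quantize the infinite dimensional one. For geodesics, results of a similar kind have been obtained by Finski \cite{Fi}. We use (b) to identify the two notions of weak solution.

\begin{thm}\label{dirichlet}
In the polarized case, $u$ is the unique energy minimizer among all Sobolev maps, in the sense of Korevaar and Schoen, from $M$ to the metric completion of $\HH$ with trace $f$. The minimal energy is $E(u)$.
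\end{thm}

The idea behind Theorem \ref{main} comes from \cite{Be2}. There the $L^2$-norms along a geodesic in $\HH$ are shown to dominate the finite dimensional geodesic. The inequality is differentiated at the two endpoints, where it is an equality. Since the tangent vector of a geodesic is constant, it gets trapped between two Toeplitz operators.

A harmonic map likewise gives $L^2$-norms $G_k$ with $H_k\leq G_k$ and equality on $\partial M$, so the normal derivative of $H_k$ lies below a Toeplitz operator. But now the derivative is not constant and there is no second endpoint. We make up for this in two ways. First, the bound for $\Delta u$ in Theorem \ref{exist} limits the curvature of $G_k$ from above. This gives a barrier in the opposite direction at the same boundary point. Second, Green's formula bounds the difference between the derivatives of $H_k$ and $G_k$ in the interior by the trace of their difference on the boundary.

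Theorem \ref{exist} is proved in section 3, Theorem \ref{main} in sections 4 and 5, and Theorem \ref{dirichlet} in section 6. In section 7 we apply the estimates of section 3 to the Wess--Zumino--Witten equation.

\section{Background and notation}

We denote the inner unit normal of $\partial M$ by $N$ and the distance to $\partial M$ by $r$. We let $\rho\geq0$ be the solution of $\Delta\rho=-1$ that vanishes on $\partial M$. Locally $\omega=i\ddbar\phi_0$, and the matrices of $\omega$ and $\omega_u$ are $g_{i\bar j}$ and $h_{i\bar j}$.

\subsection{Maps into $\HH$.}

Let $\zeta=(t,Y_1,\dots,Y_m)$ with $t\in\C$ and $Y_a\in T^{1,0}X$, and put $|\zeta|^2=|t|^2+\sum|Y_a|_\omega^2$. A real function $v$ on $M\times X$ defines a hermitian form
\begin{equation}\label{D}
\begin{split}
D_v(\zeta)&=\sum_a\nabla^2v\big(te_a+Y_a,\overline{te_a+Y_a}\big)\\
&=|t|^2\Delta v+2\re\sum\bar t\,Y_a^iv_{ai}+\sum v_{i\bar j}Y_a^i\bar Y_a^j .
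\end{split}
\end{equation}
Put $Q_u=D_{\phi_0+u}$. It depends affinely on $u$, and \eqref{sub} says that $Q_u\geq0$. Where $\omega_u>0$,
\begin{equation}\label{min}
c(u)=\min_YQ_u(1,Y),\qquad\text{attained for }\ Y_a^i=-h^{i\bar j}u_{a\bar j}.
\end{equation}
If $u$ is a weak harmonic map, $Q_u$ has a null vector almost everywhere. This follows from \eqref{min} where $\omega_u>0$, and elsewhere we can take $t=0$.

Since $\HH$ is convex, $f$ extends to a smooth map $M\to\HH$. Subtracting a large multiple of $\rho$ we get an extension $\chi_0$ with $Q_{\chi_0}(\zeta)\geq2\theta|\zeta|^2$ for some $0<\theta\leq1$. Put $b_0=\sup c(\chi_0)$ and $\chi=\chi_0-b_0\rho$. Then $\chi$ also extends $f$, and
\begin{equation}\label{chi}
Q_\chi(\zeta)\geq2\theta|\zeta|^2+b_0|t|^2 .
\end{equation}

\begin{lma}\label{comp}
If $u$ is a weak harmonic map and $v$ is a subsolution, then $v-u$ attains its maximum on $\partial M\times X$.
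\end{lma}

\begin{proof}
Let $\zeta$ be a measurable field of unit null vectors of $Q_u$, and let $\varphi=(1-\delta)v+\delta\chi-u$. Then $D_\varphi(\zeta)\geq2\delta\theta$. The Laplacian $\Delta_{M\times X}\varphi$ is bounded, so
$$
D_\varphi(\zeta)+\eta\Delta_{M\times X}\varphi\geq0
$$
for small $\eta>0$. The left hand side is a uniformly elliptic operator with bounded coefficients, applied to $\varphi$. By the maximum principle for strong solutions, \cite[Theorem 9.6]{GT}, $\varphi$ attains its maximum on the boundary. Now let $\delta\to0$.
\end{proof}

We shall also use the Aubin--Yau functional $\E$, the primitive of $\MA$ with $\E(0)=0$. For a smooth function $u$ on $M\times X$ we have $\partial_a\E(u)=\int_Xu_a\MA(u)$. Differentiating again and integrating by parts gives
\begin{equation}\label{AY}
\Delta\E(u)=\int_X\mathcal W(u)\Big/\int_X\omega^n .
\end{equation}
Positivity of $\omega_u$ plays no role here. By approximation in $W^{2,p}$ with $p$ large, \eqref{AY} holds in the sense of distributions for $u\in\mathcal C$.

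\subsection{Maps into spaces of norms.}

Let $K$ be a smooth map from $M$ to the hermitian norms on a finite dimensional space $V$. Put
$$
A^K=K^{-1}dK,\qquad\tau(K)=\operatorname{div}A^K .
$$
The endomorphisms $A_a^K$ and $\tau(K)$ are selfadjoint for $K$, and $K$ is harmonic precisely when $\tau(K)=0$. For a real function $\beta$ we have $\tau(e^\beta K)=\tau(K)+\Delta\beta$. Passing to the dual norms replaces $A^K$ by minus its transpose, so the dual of a harmonic map is harmonic.

Take normal coordinates at an interior point of $M$ and regard them as the real part of $z\in\C^m$. Let $s(z)$ be holomorphic with values in $V$, measured with $K(\re z)$. Put $s^{(a)}=2\partial s/\partial z_a+A_a^Ks$. Direct differentiation gives, at $z=0$,
\begin{equation}\label{bochner}
2\frac{\partial}{\partial z_a}\|s\|^2=\langle s^{(a)},s\rangle,\qquad
\Delta_z\|s\|^2=\langle\tau(K)s,s\rangle+\sum_a\|s^{(a)}\|^2,
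\end{equation}
where $\Delta_z$ is the Euclidean Laplacian of $\C^m$. The next two lemmas are Riemannian versions of known facts about Hermitian--Einstein metrics, cf.\ \cite{CoS}, \cite{Do1}, \cite{Wu1}.

\begin{lma}\label{matrix}
Let $\Omega$ be an open subset of the interior of $M$. Assume that $\tau(K_1)\geq q\geq\tau(K_2)$ on $\Omega$ for a real constant $q$. If $K_1\leq K_2$ on $\partial\Omega$, then $K_1\leq K_2$ on $\Omega$.
\end{lma}

\begin{proof}
Replacing $K_2$ by $e^{\delta\rho}K_2$ we may assume that $\tau(K_2)\leq q-\delta$. Let $\kappa$ be the smallest constant such that $K_1\leq\kappa K_2$ on $\overline\Omega$, and suppose that $\kappa>1$. Then equality holds at a point of $\Omega$, for a vector $s_0\neq0$. Use coordinates at that point and take $s=s_0-\frac12\sum z_aA_a^{K_2}(0)s_0$. The function $\kappa\|s\|^2_{K_2}-\|s\|^2_{K_1}$ has a minimum at $z=0$. By \eqref{bochner} its Laplacian there is at most $-\delta\|s_0\|_{K_1}^2$, a contradiction.
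\end{proof}

\begin{lma}\label{FS}
If $kL$ has no base points and $K:M\to\HH_k$ is harmonic, then $FS_k(K)$ is a subsolution.
\end{lma}

\begin{proof}
In a local frame for $L$, the function $F=k(\phi_0+FS_k(K))$ is, up to a constant, the logarithm of the squared dual norm of evaluation at $x$. In local coordinates on $X$ put $x(z)=x_0+\frac12\sum z_aY_a$. Then $D_F(1,Y)$ is the Laplacian of $F(\re z,x(z))$ at $z=0$. Evaluation at $x(z)$ is holomorphic in $z$ and the dual norms are harmonic. So this Laplacian is nonnegative by \eqref{bochner} and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Bergman kernels.}

We need four known results. In (B2) and (B3), $\Psi$ is a smooth metric of positive curvature on some line bundle $F$. Sections of $K_X+F$ have the norm $\int|s|^2e^{-\Psi}$, and $P$ is the orthogonal projection to the holomorphic sections.

\smallskip

(B1) If $\psi$ runs through a compact smooth family in $\HH$, then uniformly
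$$
B_{Hilb_k(\psi)}e^{-k\psi}=d_k(1+O(1/k)).
$$
See \cite[Theorem 4.1.1]{MM}.

(B2) If $s$ is holomorphic and $\xi$ is a smooth function, then by H\"ormander's estimate
$$
\|(1-P)(\xi s)\|^2\leq\int_X|\dbar\xi|^2_{i\ddbar\Psi}|s|^2e^{-\Psi}.
$$

(B3) There are $c_0,\delta_0>0$, depending only on $(X,\omega)$, with the following property. If $i\ddbar\Psi\geq c_0\omega$, then $\sum|s_j|^2e^{-\Psi}\geq\delta_0\omega^n$ for an orthonormal basis $s_j$ of $H^0(X,K_X+F)$. This consequence of the Ohsawa--Takegoshi theorem is \cite[Lemma 4.1]{Be2}.

(B4) Let $\psi$ be continuous with $\omega_\psi\geq0$, let $dV$ be a continuous positive volume form, and let $K_k$ be the norm $\int|s|^2e^{-k\psi}dV$ on $V_k$. Then $d_k^{-1}B_{K_k}e^{-k\psi}dV$ tends weakly to $\MA(\psi)$. This is a special case of \cite[Theorem B]{BBW}.

\section{The solution of the Dirichlet problem}

We obtain $u$ as a limit of solutions to elliptic equations.

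\begin{prop}\label{reg}
For $0<\eps\leq\theta^2/n$ there is a smooth map $u^\eps:M\to\HH$, equal to $f$ on $\partial M$, such that
\begin{equation}\label{epseq}
c(u^\eps)=\eps\tr_{\omega_{u^\eps}}\omega .
\end{equation}
It satisfies $|u^\eps|\leq C$ and the three estimates in Theorem \ref{exist}, with $C$ independent of $\eps$.
\end{prop}

The proof adapts the second order estimate of Aubin and Yau \cite{Ya} and the boundary barriers of Guan \cite{Gu} and Chen \cite{Ch}. As in He's work on geodesics \cite{He}, we estimate the Laplacian along $X$ separately. This makes an interior gradient estimate unnecessary.

\begin{proof}
We use the continuity method for
\begin{equation}\label{path}
c(u)-\eps\tr_{\omega_u}\omega=b,\qquad b=s\big(c(\chi_0)-\eps\tr_{\omega_{\chi_0}}\omega\big),\qquad 0\leq s\leq1,
\end{equation}
with boundary values $f$. For $s=1$ we have the solution $\chi_0$. Note that $0\leq b\leq b_0$ and that $b$ is bounded in $C^2$. Let $u$ be a smooth solution with $\omega_u>0$. In the first four steps all constants are independent of $s$ and $\eps$.

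\smallskip

\noindent\emph{Step 1. The linearized operator.} Let $Y$ be the minimizer in \eqref{min}. At a given point choose normal holomorphic coordinates for $\omega$ in which $h$ is diagonal, with eigenvalues $\lambda_i$. The linearization of \eqref{path} is the elliptic operator
$$
\LL v=D_v(1,Y)+\eps\sum\lambda_i^{-2}v_{i\bar i}.
$$
Put
$$
S=1+\sum|Y_a|^2_\omega+\eps\sum\lambda_i^{-2}.
$$
Then $|\LL v|\leq C\|v\|_{C^2}S$ and $\eps\sum\lambda_i^{-1}\leq CS$. Since $Q_u(1,Y)=\eps\sum\lambda_i^{-1}+b$, \eqref{chi} gives
\begin{equation}\label{barrier}
\LL(\chi-u)\geq2\theta S-2\eps\sum\lambda_i^{-1}\geq\theta S .
\end{equation}
In the last step we used $2\lambda^{-1}\leq\theta\lambda^{-2}+\theta^{-1}$ and $n\eps\leq\theta^2$. By the maximum principle $\chi\leq u$. On the other hand $\Delta u>0$, so $u$ lies below the harmonic extension of $f$ in the variable $y$. Hence
\begin{equation}\label{C0}
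0\leq u-\chi\leq Cr .
\end{equation}

\smallskip

\noindent\emph{Step 2. The bound for $\omega_u$.} With $\phi=\phi_0+u$ the equation reads
\begin{equation}\label{local}
\Delta\phi-\sum_ah^{i\bar j}\phi_{ai}\phi_{a\bar j}-\eps h^{i\bar j}g_{i\bar j}=b .
\end{equation}
Put $Z_a=e_a+Y_a$ and apply $\partial_l\partial_{\bar l}$. At the chosen point we get
\begin{align*}
\LL(h_{l\bar l})={}&\sum_{a,j}\lambda_j^{-1}\big(|Z_ah_{l\bar j}|^2+|\bar Z_a\phi_{jl}|^2\big)
+\eps\sum_{i,j}\big(\lambda_i^{-2}\lambda_j^{-1}+\lambda_i^{-1}\lambda_j^{-2}\big)|\partial_lh_{i\bar j}|^2\\
&+\eps\sum_i\lambda_i^{-1}\partial_l\partial_{\bar l}g_{i\bar i}+b_{l\bar l}.
\end{align*}
In each of the first two sums we keep only the first term, with $j=l$. Since $\partial_lh_{i\bar l}=\partial_ih_{l\bar l}$, this leaves
$$
\LL(h_{l\bar l})\geq\lambda_l^{-1}\Gamma(h_{l\bar l})-CS,\qquad
\Gamma(v):=\sum_a|Z_av|^2+\eps\sum_i\lambda_i^{-2}|v_i|^2 .
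$$
Let $\sigma=g^{i\bar j}h_{i\bar j}$. The first derivatives of $g$ vanish at the point, and its second derivatives contribute $O(S\sigma)$ to $\LL\sigma$. Summing over $l$ and using the Cauchy--Schwarz inequality we find
$$
\LL\sigma\geq\Gamma(\sigma)/\sigma-CS(1+\sigma).
$$
Now $\LL\log\sigma=\LL\sigma/\sigma-\Gamma(\sigma)/\sigma^2$, so $\LL\log\sigma\geq-CS$ where $\sigma\geq1$. By \eqref{barrier}, if $C_1$ is large, $\log\sigma+C_1(\chi-u)$ has its maximum either on the boundary or where $\sigma<1$. On the boundary $\sigma$ is determined by $f$. Thus $\omega_u\leq C\omega$. Together with \eqref{C0} and linear elliptic estimates on $X$, this also bounds the gradient of $u$ along $X$.

\smallskip

\noindent\emph{Step 3. The bound for $\Delta u$ on the boundary.} Let $B=\{|x|<1\}$ be a coordinate ball centered at an arbitrary point of $X$, taken from a uniform family of charts. Let $\xi$ be a real constant unit vector field on $B$. Differentiating \eqref{local} gives
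$$
\LL(\xi\phi)=\eps h^{i\bar j}\xi g_{i\bar j}+\xi b .
$$
So $v=\xi(u-\chi)$ satisfies $|\LL v|\leq CS$. It is bounded by Step 2, and it vanishes over $\partial M$. Choose first $C_2$ and then $C_3$ large. The two functions
$$
\pm v-C_2|x|^2+C_3(\chi-u)
$$
are then nonpositive on the boundary of $M\times B$, and $\LL$ applied to them is positive. They are therefore nonpositive everywhere. For $x=0$ this and \eqref{C0} give $|v|\leq Cr$, so $\partial_N\xi u$ is bounded on $\partial M$. The derivatives of $\xi u$ along $\partial M$ are determined by $f$, and so is the positive matrix $h$. Equation \eqref{local} now shows that $\Delta u\leq C$ on $\partial M\times X$.

\smallskip

\noindent\emph{Step 4. The bound for $\Delta u$ in the interior.} In a unitary frame for $\omega$ the left hand side of \eqref{path} equals
\begin{equation}\label{bellman}
\min_{Y,\,U}\ \big\{Q_u(1,Y)+\eps\tr(UhU-2U)\big\}.
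\end{equation}
Here $U$ runs through the positive hermitian matrices, and the minimum occurs for $U=h^{-1}$. In particular it is a concave function of $(\Delta u,u_{ai},h)$. Differentiate \eqref{path} twice along the geodesics of $M$ in the directions $e_c$, using parallel frames, and sum over $c$. Concavity and the Ricci identity give
$$
\Delta b\leq\LL(\Delta u)+2\re\sum_{a,c}\mathrm{Ric}_{ac}\,Y_a^iu_{ci}.
$$
Since $u_{ci}=-h_{i\bar j}\bar Y_c^j$ and $h$ is bounded, the last term is $O(S)$. So $\LL(\Delta u+C_4(\chi-u))>0$ for $C_4$ large, and Step 3 implies that $\Delta u\leq C$ everywhere. The equation then shows that
\begin{equation}\label{rest}
\sum_a|\dbar u_a|^2_{\omega_u}+\eps\sum\lambda_i^{-1}\leq C .
\end{equation}
As $\omega_u\leq C\omega$, the third estimate of Theorem \ref{exist} follows.

\smallskip

\noindent\emph{Step 5. Existence.} Now fix $\eps$. The set of $s$ for which \eqref{path} is solvable is open, since $\LL$ is elliptic with no term of order zero. By Step 2 and \eqref{rest}, the minimizers in \eqref{bellman} satisfy $|Y|\leq C_\eps$ and $C_\eps^{-1}\leq U\leq C_\eps$. We may therefore restrict the minimum to this compact set (a similar device is used in \cite{Wa}). Then $u$ solves a Bellman equation, given by a family of uniformly elliptic linear operators with uniformly smooth coefficients. For such equations with smooth Dirichlet data, the $C^{2,\alpha}$-norm up to the boundary is bounded in terms of $\sup|u|$ and the data, for some $\alpha>0$. This is the Evans--Krylov theorem in the form given by Safonov \cite{Sa}. Schauder estimates bound all higher derivatives. So the set of $s$ is also closed, and it contains $0$.
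\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Uniqueness follows from Lemma \ref{comp}. The functions $u^\eps$ have fixed smooth boundary values and uniformly bounded Laplacians on $M\times X$. Hence they are bounded in every $W^{2,p}$. As $\eps\to0$, a subsequence converges weakly in these spaces, and strongly in $C^1$, to some $u\in\mathcal C$. The three estimates and the condition $Q_u\geq0$ pass to the limit. By \eqref{AY} and \eqref{epseq},
\begin{equation}\label{neps}
\Delta\E(u^\eps)=\int_Xc(u^\eps)\MA(u^\eps)=n\eps .
\end{equation}
Since $\E$ is continuous under uniform convergence of $\omega$-plurisubharmonic functions, $\E(u)$ is harmonic on $M$. Now $Q_u\geq0$ implies $\mathcal W(u)\geq0$, and by \eqref{AY} the fiber integrals of $\mathcal W(u)$ vanish. So $\mathcal W(u)=0$ almost everywhere.
\end{proof}

By uniqueness, the whole family $u^\eps$ tends to $u$ in $C^1(M\times X)$.

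\section{Approximation of harmonic maps}

In this and the next two sections $\omega$ is the curvature of $L$, $k$ is large, and constants are independent of $k$. Choose $\eps=\eps_k\leq1/k$ so small that $\|u^\eps-u\|_{C^1}\leq k^{-2}$. As in \cite{Be2}, we compensate for the canonical bundle with a fixed multiple $\ell$ of $\chi$. Put
$$
w=(k-\ell)u^\eps+\ell\chi-\log\frac{\omega_\chi^n}{\omega^n},\qquad
\|s\|^2_{G}=\int_X|s|^2e^{-w}\MA(0).
$$
Then $G=G_k$ is a smooth map $M\to\HH_k$ which agrees with $H=H_k$ on $\partial M$. Moreover
\begin{equation}\label{w}
w=ku+w_\infty+O(1/k)\ \text{ in }C^1,\qquad\Delta w\leq Ck,
\end{equation}
where $w_\infty$ is a $C^1$ function independent of $k$. The second estimate comes from Proposition \ref{reg}.

Write $kL=K_X+F$. Up to a constant factor, $G$ is the norm defined by the metric
$$
\Psi=(k-\ell)(\phi_0+u^\eps)+\ell(\phi_0+\chi)-\log\det(g_{i\bar j}+\chi_{i\bar j})
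$$
on $F$. We have $D_\Psi(\zeta)\geq(2\ell\theta-C)|\zeta|^2$, with $C$ independent of $\ell$. We fix $\ell$ so that $2\ell\theta-C\geq c_0$, the constant in (B3).

Put $A=A^H$ and $T=A^G$. Differentiation under the integral sign shows that $T_a$ is a Toeplitz operator,
$$
T_as=-P(w_as).
$$

\begin{prop}\label{curv}
We have $-Ck\leq\tau(G)\leq0$, and for $s\in V_k$
\begin{equation}\label{hankel}
\sum_a\|(1-P)(w_as)\|^2\leq Ck\|s\|_G^2 .
\end{equation}
\end{prop}

\begin{proof}
This is Berndtsson's curvature computation \cite{Be1}, summed over the frame. For fixed $s$ we compute $\Delta\|s\|_G^2$ in two ways:
$$
\langle\tau(G)s,s\rangle_G+\sum_a\|T_as\|_G^2=\int_X\Big(\sum_aw_a^2-\Delta w\Big)|s|^2e^{-w}\MA(0).
$$
By Pythagoras' theorem this means that
$$
-\langle\tau(G)s,s\rangle_G=\int_X\Delta w\,|s|^2e^{-w}\MA(0)-\sum_a\|(1-P)(w_as)\|^2 .
$$
Since $D_\Psi>0$ we have $\Delta w>\sum|\dbar w_a|^2_{i\ddbar\Psi}$. So the right hand side is nonnegative by (B2). The other two claims now follow from $\Delta w\leq Ck$.
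\end{proof}

Notice that only the sum over $a$ has a sign. Along a single geodesic of $M$ the norms $G$ need not be positively curved.

\begin{proof}[Proof of Theorem \ref{main} (a)]
By (B1), $FS_k(H)-u\leq Ck^{-2}$ over $\partial M$. Lemmas \ref{FS} and \ref{comp} extend this bound to all of $M\times X$. For the other direction, Proposition \ref{curv} and Lemma \ref{matrix} give $H\leq G$. A smaller norm has a larger Bergman function, so by (B3) and \eqref{w}
$$
B_H\geq B_G\geq C^{-1}e^{ku}.
$$
Since $d_k\leq Ck^n$, the lower bound follows.
\end{proof}

The upper bound in (a) also limits how much larger than $H$ the norm $G$ can be. If $s_j$ is an orthonormal basis for $H$, then
\begin{equation}\label{trace}
\sum_j\|s_j\|_G^2=\int_XB_He^{-w}\MA(0)\leq Cd_k .
\end{equation}
In particular, on all of $M$,
\begin{equation}\label{sandwich}
H\leq G\leq Cd_kH .
\end{equation}

\section{The convergence of derivatives}

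We begin at the boundary. The first inequality in \eqref{sandwich} is an equality there and can be differentiated. The second one has to be improved first.

\begin{prop}\label{pinch}
At every point of $\partial M$,
$$
T(N)-C\sqrt{k\log k}\leq A(N)\leq T(N).
$$
\end{prop}

\begin{proof}
Let $\delta=\sqrt{\log k/k}$. On the collar $\Omega=\{0<r<\delta\}$ put $\beta=C_1k(2\delta r-r^2)$. For large $k$,
$$
\Delta\beta=C_1k\big(-2+2(\delta-r)\Delta r\big)\leq-C_1k .
$$
If $C_1$ is large, Proposition \ref{curv} gives $\tau(G)\geq-C_1k\geq\tau(e^\beta H)$. For $r=0$ we have $G=e^\beta H$. For $r=\delta$ we have $\beta=C_1\log k$, so $G\leq e^\beta H$ by \eqref{sandwich}. Lemma \ref{matrix} now shows that
$$
H\leq G\leq e^\beta H
$$
on the collar, with equalities on $\partial M$. Differentiating in the direction $N$ we get
$$
A(N)\leq T(N)\leq A(N)+2C_1k\delta .\qedhere
$$
\end{proof}

If $v$ is tangent to $\partial M$, then $A(v)=T(v)$. For any unit vector $v$, the symbol of $k^{-1}T(v)$ is $-\partial_vu+O(1/k)$ by \eqref{w}. So the proposition proves part (b) of Theorem \ref{main}.

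In the interior $A_a$ and $T_a$ are selfadjoint for different scalar products. We measure their difference by its Hilbert--Schmidt norm $\|\cdot\|_{G,H}$ as a map from $(V_k,G)$ to $(V_k,H)$, and put
$$
\eta_k(y)^2=\frac1{d_k}\sum_a\|A_a-T_a\|^2_{G,H}.
$$
The operators $T_a$ have size $k$, so the next estimate gains a full power of $k$.

\begin{prop}\label{interior}
$\int_M\eta_k^2\,dy\leq C$.
\end{prop}

\begin{proof}
Let $R=G^{-1}H$. Then $\partial_aR=RA_a-T_aR$, so
$$
\partial_a\tr R=\tr R(A_a-T_a).
$$
Since $A_a$ is selfadjoint for $H$ and $T_a$ is selfadjoint for $G$, the operator $RA_a-T_aR$ is the adjoint of $A_a-T_a:(V_k,G)\to(V_k,H)$. As $\tau(H)=0$, a second differentiation gives
$$
\Delta\tr R=d_k\eta_k^2-\tr\big(R\,\tau(G)\big)\geq d_k\eta_k^2 .
$$
The identity is familiar from gauge theory, cf.\ \cite{Do1}, and the inequality follows from Proposition \ref{curv}. On $\partial M$, $R$ is the identity. Green's formula therefore gives
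$$
d_k\int_M\eta_k^2\leq\int_{\partial M}\tr\big(T(N)-A(N)\big).
$$
The integral of $\tr A(N)$ is zero, since $\tr A$ has no divergence. By (B1), on $\partial M$,
$$
\tr T(N)=-\int_X\partial_Nw\;B_Ge^{-kf}\MA(f)=-kd_k\,\partial_N\E(u^\eps)+O(d_k).
$$
By \eqref{neps} the integral of this over $\partial M$ is $kd_kn\eps\operatorname{Vol}(M)+O(d_k)$. That is $O(d_k)$, because $\eps\leq1/k$.
\end{proof}

Let $\nu'_{k,v}$ be the normalized spectral measure of $k^{-1}T(v)$. The following lemma is standard when $\omega_u$ is smooth and positive. We prove it in the appendix.

\begin{lma}\label{toeplitz}
For unit vectors $v\in TM$ the measures $\nu'_{k,v}$ are supported in a fixed compact interval. For each $v$ they converge weakly to $\mu_v$.
\end{lma}

\begin{proof}[Proof of Theorem \ref{main} (c) and (d)]
We may assume that $|v|=1$. At boundary points (c) follows from (b), the lemma and the min-max principle.

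At an interior point, let $s_i$ be an $H$-orthonormal basis of eigenvectors of $A(v)$, with eigenvalues $\alpha_i$. Let $t_j$ be a $G$-orthonormal basis of eigenvectors of $T(v)$, with eigenvalues $\beta_j$. Write $t_j=\sum_iI_{ij}s_i$ and let $J=I^{-1}$. Then
$$
\sum_{i,j}(\alpha_i-\beta_j)^2|I_{ij}|^2=\|A(v)-T(v)\|^2_{G,H}\leq d_k\eta_k^2,
$$
and by \eqref{trace}
$$
\sum_{i,j}|J_{ji}|^2=\sum_i\|s_i\|_G^2\leq Cd_k .
$$
All row sums and column sums of the matrix $(I_{ij}J_{ji})$ equal $1$. If $F$ has Lipschitz constant $1$, the Cauchy--Schwarz inequality therefore gives
$$
\Big|\int F\,d\nu_{k,v}-\int F\,d\nu'_{k,v}\Big|
=\frac1{d_k}\Big|\sum_{i,j}\big(F(\alpha_i/k)-F(\beta_j/k)\big)I_{ij}J_{ji}\Big|\leq C\frac{\eta_k(y)}{k}.
$$
By Proposition \ref{interior}, the series $\sum_k(\eta_k/k)^2$ is integrable over $M$. Hence $\eta_k(y)/k\to0$ for almost all $y$, and (c) follows from Lemma \ref{toeplitz}.

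The energy density $\mathbf e_k$ of $H_k$ is the sum over $a$ of the second moments of $\nu_{k,e_a}$. The energy density $\mathbf e$ of $u$ is the corresponding sum for $\mu_{e_a}$. So (c) gives $\liminf\mathbf e_k\geq\mathbf e$ almost everywhere. On the other hand, $H_k$ minimizes energy, so
$$
\limsup E_k(H_k)\leq\lim E_k(G_k)=E(u)
$$
by Lemma \ref{toeplitz} and dominated convergence. The first fact shows that $\int(\mathbf e-\mathbf e_k)_+\to0$. The second then shows that $\int|\mathbf e-\mathbf e_k|\to0$.
\end{proof}

\section{The Dirichlet principle}

Let $\dist$ be the geodesic distance of $\HH$. The completion $\overline\HH$ is a CAT(0) space, \cite{CC}, \cite{Da}. Since $\dist$ is dominated by the sup norm, $u$ defines a Lipschitz map $M\to\overline\HH$, the uniform limit of the maps $u^\eps$.

We recall what we need from \cite{KS}. A Sobolev map $\psi$ to $\overline\HH$ has an energy density. It is the weak limit in the interior, as $\delta\to0$, of
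$$
\frac{c_m}{\delta^{m+2}}\int_{B(y,\delta)}\dist^2(\psi(y),\psi(y'))\,dy'.
$$
Here $c_m$ is $m+2$ divided by the volume of the unit ball. The total energy $E^{KS}$ is lower semicontinuous under $L^2$-convergence. Two Sobolev maps on adjacent domains with the same trace form a Sobolev map on the union, and their energies add. Finally, there is only one minimizer with a given trace. These are Theorems 1.5.1, 1.6.1, 1.12.3 and 2.2 in \cite{KS}.

\begin{prop}\label{first}
Let $\varphi:M\to\HH$ be smooth and let $\psi:M\to\overline\HH$ be a Sobolev map with the same trace. Then $E^{KS}(\varphi)=E(\varphi)$, and
$$
E^{KS}(\psi)\geq E(\varphi)-2\int_M\|c(\varphi)\|_{L^2(\MA(\varphi))}\dist(\varphi,\psi)\,dy .
$$
\end{prop}

\begin{proof}
Extend $\varphi$ smoothly to a slightly larger Riemannian manifold, and extend $\psi$ by $\varphi$. For $y\in M$ and small $\xi\in T_yM$ put $y'=\exp_y\xi$ and
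$$
c_\xi=\nabla^2\varphi(\xi,\xi)-|\dbar(\partial_\xi\varphi)|^2_{\omega_\varphi}.
$$
This is a function on $X$. It is a quadratic form in $\xi$, with trace $c(\varphi)$.

Let $\gamma$ be the weak geodesic from $\varphi(y)$ to $\varphi(y')$. We compare it with the two curves in $\HH$
$$
\gamma^\pm(t)=\varphi(\exp_yt\xi)+\tfrac12t(1-t)\big(c_\xi\pm C_1|\xi|^3\big),
$$
which have the same endpoints. Taylor's formula gives $c(\gamma^\pm)=\mp C_1|\xi|^3+O(|\xi|^3)$, with an error term independent of $C_1$. Take $C_1$ so large that $c(\gamma^-)>0>c(\gamma^+)$ for $\xi\neq0$. Then $\gamma^-\leq\gamma$ by Lemma \ref{comp}. Let $\gamma^\eps$ be the smooth approximations of $\gamma$ from Proposition \ref{reg}. At an interior maximum of $\gamma^\eps-\gamma^+$ we would have $Q_{\gamma^+}\geq Q_{\gamma^\eps}\geq0$, which is impossible. So $\gamma\leq\gamma^+$. Differentiating at $t=0$ we find that, uniformly on $X$,
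\begin{equation}\label{velocity}
\dot\gamma(0)=\partial_\xi\varphi+\tfrac12c_\xi+O(|\xi|^3).
\end{equation}
By \cite{Ch}, the distance between the endpoints is the length of $\dot\gamma(0)$. This proves that $E^{KS}(\varphi)=E(\varphi)$.

We next prove an inequality at a fixed small scale $\delta$. Assume for the moment that $\psi$ is merely measurable, and that on $M$ it takes finitely many values, all in $\HH$. Put $p=Hilb_k(\varphi)$ and $q=Hilb_k(\psi)$. A prime will denote evaluation at $y'$ instead of $y$. The function $\dist_k^2$ is convex on $\HH_k\times\HH_k$, so
$$
\dist_k^2(q,q')-\dist_k^2(p,p')\geq-2\langle\exp_p^{-1}p',\exp_p^{-1}q\rangle-2\langle\exp_{p'}^{-1}p,\exp_{p'}^{-1}q'\rangle .
$$
Integrate over all pairs $(y,y')$ at distance less than $\delta$. Since $p=q$ outside $M$, the integral of the right hand side is at least
\begin{equation}\label{mean}
-4\int_M\Big\|\int_{B(y,\delta)}\exp_p^{-1}p'\,dy'\Big\|\dist_k(p,q)\,dy .
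\end{equation}

The vector $\exp_p^{-1}p'$ is the initial tangent of a geodesic in $\HH_k$. Theorem \ref{main} (b) for an interval, together with \eqref{velocity}, shows that in operator norm
$$
\limsup_{k\to\infty}\big\|k^{-1}\exp_p^{-1}p'+T_{k,\,\partial_\xi\varphi+c_\xi/2}\big\|\leq C|\xi|^3 .
$$
Since $dy'=(1+O(|\xi|^2))d\xi$,
$$
\int_{B(y,\delta)}\big(\partial_\xi\varphi+\tfrac12c_\xi\big)dy'=\frac{\delta^{m+2}}{2c_m}\big(c(\varphi)+O(\delta)\big).
$$
For a real symbol $F$ we have $\tr T_{k,F}^2\leq\tr T_{k,F^2}$, and by (B1) the latter is $d_k\int F^2\MA(\varphi)+o(d_k)$. Moreover the distances $\dist_k$ converge to the corresponding distances in $\HH$, by \cite{CS} or by Theorem \ref{main} (d). The distances and operators involved are bounded uniformly in $k$, $y$ and $y'$. So we can let $k\to\infty$ in \eqref{mean}, and obtain
$$
\frac{c_m}{\delta^{m+2}}\iint\big(\dist^2(\psi,\psi')-\dist^2(\varphi,\varphi')\big)
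\geq-2\int_M\big(\|c(\varphi)\|+C\delta\big)\dist(\varphi,\psi)\,dy .
$$
The constant depends only on $\varphi$. Both sides are continuous under $L^2$-convergence of $\psi$, so the inequality holds for the given Sobolev map. Letting $\delta\to0$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dirichlet}]
Take $\varphi=u^\eps$. Since $0\leq c(u^\eps)\leq\Delta u^\eps\leq C$, \eqref{neps} gives $\|c(u^\eps)\|^2\leq C\eps$. The derivatives $u^\eps_a$ converge uniformly, and the measures $\MA(u^\eps)$ converge weakly on each fiber. Hence $E(u^\eps)\to E(u)$. Proposition \ref{first} now shows that $E^{KS}(\psi)\geq E(u)$ for every competitor $\psi$. By lower semicontinuity $E^{KS}(u)\leq E(u)$. So $u$ is the minimizer, and its energy is $E(u)$.
\end{proof}

\section{The Wess--Zumino--Witten equation}

We return to an arbitrary K\"ahler class on $X$. Suppose that $M$ is itself K\"ahler, with K\"ahler form $\alpha$ and complex dimension $p$. Consider the equation
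\begin{equation}\label{wzw}
(\omega+i\ddbar_{M\times X}u)^{n+1}\wedge\alpha^{p-1}=0 .
\end{equation}
It was introduced by Donaldson \cite{Do2} for $p=1$, and by Wu \cite{Wu1} for domains in $\C^p$. Following Wu, call an upper semicontinuous function $v$ \emph{subharmonic on graphs} if $\phi_0+v$ becomes subharmonic on $M$ when restricted to the graph of any local holomorphic map from $M$ to $X$. His candidate for a solution is the supremum of all such functions with boundary values at most $f$.

\begin{thm}
For every smooth map $f:\partial M\to\HH$, this supremum belongs to $\mathcal C$, has boundary values $f$, and solves \eqref{wzw} almost everywhere.
\end{thm}

\begin{proof}
Let $e_1,\dots,e_p$ now be a unitary frame of $T^{1,0}M$, and let $\Delta v=\sum v_{a\bar a}$. Define $D_v$ by the first line of \eqref{D}, and define $c(u)$ by \eqref{min}. Then
$$
c(u)=\Delta u-\sum_ah^{i\bar j}u_{\bar ai}u_{a\bar j}.
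$$
Define $\mathcal W(u)$ as in \eqref{weak}, with $\partial u_{\bar a}\wedge\dbar u_a$ in place of $\partial u_a\wedge\dbar u_a$. The left hand side of \eqref{wzw} is a positive constant times $\mathcal W(u)\wedge\alpha^p$.

The computations of sections 2.1 and 3 are unchanged, with $u_{ai}$ replaced by $u_{\bar ai}$. Two points need comment. The operator $\LL$ is still elliptic, because a real covector on $M$ that annihilates $T^{1,0}M$ is zero. In Step 4 we differentiate along a real orthonormal frame as before, and use that parallel transport and the Ricci tensor preserve $T^{1,0}M$. We thus get smooth solutions $u^\eps$ of \eqref{epseq}, converging to a function $u\in\mathcal C$ that solves \eqref{wzw}.

It remains to identify $u$ with the supremum. For smooth $v$, the Laplacian of $\phi_0+v$ along a graph with tangent vectors $e_a+Y_a$ is $Q_v(1,Y)$. So each $u^\eps$ is a competitor. Conversely, let $v$ be any competitor, and suppose that $(1-\delta)v+\delta\chi-u^\eps$ has a positive maximum. It is attained in the interior. Restricting to graphs through the maximum point we get $Q_{u^\eps}\geq\delta Q_\chi$ there. Hence $c(u^\eps)\geq2\delta\theta$ and $\omega_{u^\eps}\geq2\delta\theta\omega$ at that point. This contradicts \eqref{epseq} if $n\eps<4\delta^2\theta^2$. Letting first $\eps$ and then $\delta$ tend to zero we conclude that $v\leq u$.
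\end{proof}

\section{Appendix: Toeplitz operators for degenerate metrics}

Here we prove Lemma \ref{toeplitz}. We use the method of moments, as in the appendix of \cite{Be2}. The form $\omega_u$ may be degenerate, so H\"ormander's estimate does not control the commutator of $P$ with a general symbol. For the symbols we need, \eqref{hankel} takes its place.

Fix a unit vector $v\in T_yM$ and put $\xi_k=-k^{-1}\partial_vw$, so that $k^{-1}T(v)=P\xi_kP$. By \eqref{w}, $\xi_k$ tends uniformly to $-\partial_vu$. This gives the claim about the supports. By \eqref{hankel},
$$
\|(1-P)\xi_kP\|\leq Ck^{-1/2}.
$$
Since
$$
P\xi_k^{j}P-P\xi_k^{j-1}P\xi_kP=P\xi_k^{j-1}(1-P)\xi_kP,
$$
induction gives $\|(P\xi_kP)^j-P\xi_k^jP\|\leq C_jk^{-1/2}$. Taking traces we find
$$
\int_\R x^j\,d\nu'_{k,v}=\frac1{d_k}\int_X\xi_k^j\,B_Ge^{-w}\MA(0)+O(k^{-1/2}).
$$
If $w$ is replaced by $ku+w_\infty$, the measure $B_Ge^{-w}\MA(0)$ changes by a factor $1+O(1/k)$. So we can apply (B4) with $\psi=u(y,\cdot)$ and $dV=e^{-w_\infty}\MA(0)$. The right hand side then tends to
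$$
\int_X(-\partial_vu)^j\,\MA(u(y,\cdot))=\int_\R x^j\,d\mu_v .
$$
On a compact interval, convergence of all moments implies weak convergence, and the lemma is proved.

\end{document}
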